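\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\d}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\bR}{\mathbf R}
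\newcommand{\bp}{\mathbf p}
\newcommand{\I}{\mathcal I}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pen}{\mathrm{pen}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title[Perceptron models with general spins]{Perceptron models with general spins, and a counterexample to the Hamilton--Jacobi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the limit free energy of perceptron models with independent bounded vector spins of arbitrary law, at every density of patterns. The activation function is any continuous function of subquadratic growth, and it may be random and depend on the empirical measure of the spins. The limit is an infimum, over this empirical measure, of variational formulas of the type found by Chen and Mourrat for Ising spins. A key step is to show that the expected maximum of a Gaussian vector with a transitive symmetry group is concave in the covariance. We also show that, in contrast with the Ising case, the limit need not solve the associated Hamilton--Jacobi equation. There is a bipartite spin glass with symmetric four-valued spins whose limit free energy is strictly larger than the viscosity solution. This disproves a conjecture of Mourrat.
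\end{abstract}

\maketitle

\section{Introduction}

\subsection{Perceptron models and Hamilton--Jacobi equations}

Let $(g_{ij})$ be independent standard Gaussian variables, and let $(M_N)$ be integers with $M_N/N\to\lambda\in(0,\infty)$. The perceptron with spin law $\mu$ and activation function $U$ has free energy
\begin{equation}\label{e.basic}
-\frac1N\E\log\int\exp\bigg(\sum_{j=1}^{M_N}U\Big(\frac1{\sqrt N}\sum_{i=1}^Ng_{ij}\sigma_i\Big)\bigg)\,\d\mu^{\otimes N}(\sigma).
\end{equation}
If $e^U$ is the Laplace transform of a measure, then this is a bipartite spin glass. For such $U$ and for the Ising law $\mu_\I:=\frac12(\delta_{-1}+\delta_1)$, Chen and Mourrat \cite[Theorem~1.4]{CM} proved two statements about an enriched version of \eqref{e.basic}: its limit is given by a variational formula, and this limit is the viscosity solution of a Hamilton--Jacobi equation. Both rely on a convexity property of $\mu_\I$ which fails for general~$\mu$. We determine what happens to these two statements for arbitrary spins. The first one extends, with an additional infimum. The second one becomes false.

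For general activation functions, the limit of \eqref{e.basic} was found for uniform Ising and spherical spins in \cite{OAI1,OAI2}. Fu and Sohn allowed for random activation functions; see \cite[Sections~1.2 and~7.3]{CM} for this and other references. Beyond these two spin distributions, the results that we know of at arbitrary density and temperature are bounds, and exact formulas under log-concavity assumptions \cite{CCGM}. Predictions for Ising spins with labelled patterns are in \cite[Section~7.4]{CM}, and predictions for multi-index models are in \cite{MZ}.

For spin glasses with a Gaussian Hamiltonian, Mourrat \cite{M} bounded the free energy from below by the viscosity solution and conjectured that equality holds. The conjecture was proved for centered Ising spins in \cite{CIM}. Convergence of the free energy for general spins is due to Ho \cite{Ho2}. The limit was then expressed as a minimum of viscosity solutions, indexed by the magnetization in \cite{BM} and by the empirical measure of the spins in \cite{CHI}. The latter paper leaves open whether this minimum is the conjectured solution.

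\subsection{The model and the variational formula}

We fix $D\ge1$. Symmetric $D$-by-$D$ matrices are ordered by the cone $S^D_+$ of positive semidefinite matrices, and $a\cdot b:=\tr(ab^\intercal)$. Let $\cQ$ be the set of bounded, right-continuous, increasing paths $q:[0,1)\to S^D_+$. We write $q(1)$ for the left limit at $1$ and $\la p,q\ra:=\int_0^1p\cdot q$. For $\psi:\cQ\to\R$, we set $\psi^*(p):=\sup_{q\in\cQ}\{\la p,q\ra-\psi(q)\}$.

Given a partition $0=\zeta_0<\zeta_1<\dots<\zeta_{k+1}=1$, let $(v_\alpha)_{\alpha\in\N^k}$ be the weights of the Poisson--Dirichlet cascade with parameters $\zeta_1,\dots,\zeta_k$. We set $\alpha\wedge\alpha':=\zeta_l$ if the last common ancestor of $\alpha$ and $\alpha'$ has depth~$l$. For a step path $q$ on this partition, $w^q$ is a centered $\R^D$-valued Gaussian process with covariance $q(\alpha\wedge\alpha')$. Indices or tildes on $w$ denote independent processes. The functionals below do not depend on the partition, and they are extended from step paths to $\cQ$ by continuity.

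Let $\mu$ and $\pi$ be probability measures on compact metric spaces $\cX$ and $\Theta$, and let $x:\cX\times\Theta\to\R^D$ be continuous. Each site $i$ carries a quenched mark $\theta_i$, and the marks are independent with law $\pi$. For $\sigma\in\cX^N$, we set $x_i:=x(\sigma_i,\theta_i)$ and $L_N:=\frac1N\sum_i\delta_{(\sigma_i,\theta_i)}$. The activation functions $(U_j)$ are independent copies of a random function $U(s,\nu)$, where $s\in\R^D$ and $\nu$ is a probability measure on $\cX\times\Theta$. We assume that $U$ takes values in a fixed equicontinuous family, for the weak topology in $\nu$, and that for every $\eps>0$ there is a constant $C_\eps$ with
\begin{equation}\label{e.growth}
|U(s,\nu)|\le\eps|s|^2+C_\eps.
\end{equation}
For a pair of step paths $q=(q_1,q_2)$, we set $S_j:=N^{-1/2}\sum_ig_{ij}x_i+\tilde w_j^{q_2}(\alpha)$ and
\begin{multline}\label{e.F}
\bar F_N(q):=-\frac1N\E\log\sum_\alpha v_\alpha\int\exp\bigg(\sum_{j=1}^{M_N}U_j(S_j,L_N)\\
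+\sum_{i=1}^N\Big(\sqrt2\,w_i^{q_1}(\alpha)\cdot x_i-x_i\cdot q_1(1)x_i\Big)\bigg)\d\mu^{\otimes N}(\sigma).
\end{multline}
The model without enrichment is the case $q=0$.

Let $\cM$ be the set of probability measures $\nu$ on $\cX\times\Theta$ with second marginal $\pi$ and with finite entropy relative to $\mu\otimes\pi$. For $\nu\in\cM$, we set $Q_\nu:=\int xx^\intercal\,\d\nu$. For $h:\cX\times\Theta\to\R$ bounded and measurable, and $r\in\cQ$, we define
\begin{gather*}
\Lambda(h,r):=\int\bigg(\E\log\sum_\alpha v_\alpha\int e^{h+\sqrt2w^r(\alpha)\cdot x-x\cdot r(1)x}\,\d\mu\bigg)\d\pi,\\
\psi_\nu(r):=\sup_h\Big\{\int h\,\d\nu-\Lambda(h,r)\Big\}.
\end{gather*}
Finally, let $z$ be a standard Gaussian vector in $\R^D$. For $p\in\cQ$ with $p\le Q_\nu$, we set
\begin{equation}\label{e.A}
\cA_\nu(p):=-\E\log\sum_\alpha v_\alpha\,\E_z\exp U\Big(w^{q_2+p}(\alpha)+\sqrt{Q_\nu-p(1)}\,z,\ \nu\Big).
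\end{equation}

\begin{theorem}[Free energy of general perceptrons]\label{t.main}
For every $\nu\in\cM$, the function $\psi_\nu$ is convex. For every pair of step paths $q$, we have
\begin{equation}\label{e.main}
\lim_{N\to\infty}\bar F_N(q)=\inf_{\nu\in\cM}\ \sup_{p\in\cQ,\ p\le Q_\nu}\big\{\la p,q_1\ra+\lambda\cA_\nu(p)-\psi_\nu^*(p)\big\}.
\end{equation}
\end{theorem}

\begin{remark}[Special cases]\label{r.cases}
Suppose that $\mu=\mu_\I$, $x=\sigma$, there are no marks, and $U$ does not depend on $\nu$. Then $\psi_\nu\ge\psi_{\mu_\I}$, and the infimum is attained at $\nu=\mu_\I$. With $U(s)=\log\int e^{\sqrt{2t}sv-(t+q_2(1))v^2}\d\rho(v)$, and with $q_2/t$ in place of $q_2$, we recover the formula of \cite[Theorem~1.4]{CM} for a second layer of law~$\rho$.

The time variable and the auxiliary Gaussian noise of \cite[Section~7]{CM} can be absorbed into $U$ in the same way. Theorem~\ref{t.main} thus proves the predictions made there for Ising spins. This includes the Gaussian mixture of \cite[Section~7.4]{CM}, in which $\nu$ is the magnetization profile.

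With $D>1$, the theorem covers two-layer networks with a fixed number of hidden units. The choice $x=(\sigma,\theta)$ gives teacher--student models, with no matching assumption between teacher and student. The theorem does not cover spherical spins, hard constraints, or the discontinuous activation functions allowed in \cite{OAI1} for Ising spins.
\end{remark}

\begin{remark}
Without marks, $\psi_\nu$ is, up to an additive constant, the initial condition of the equation indexed by $\nu$ in \cite{CHI}. Its convexity was known for $\pm1$ spins \cite{BM,CIM,Ho1}. By Theorem~\ref{t.main}, the Hopf formula of \cite{CX} applies to all the equations in \cite{CHI}.
\end{remark}

\subsection{The bipartite model and viscosity solutions}

We now take $D=1$. Let $\mu_1,\mu_2$ be compactly supported probability measures on $\R$, and let
\begin{equation*}
\bar F_N^{\rm bip}(t,0):=-\frac1N\E\log\iint\exp\bigg(\sqrt{\frac{2t}N}\sum_{i,j=1}^Ng_{ij}\sigma_iv_j-\frac tN|\sigma|^2|v|^2\bigg)\d\mu_1^{\otimes N}(\sigma)\,\d\mu_2^{\otimes N}(v).
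\end{equation*}
This quantity converges, by Theorem~\ref{t.main} or by \cite{Ho2}. The enriched version $\bar F_N^{\rm bip}(t,q)$ is obtained by adding to each layer a cascade field, as on the second line of \eqref{e.F}. The cascade transform of a measure $\mu$ is
\begin{equation*}
\phi_\mu(r):=-\E\log\sum_\alpha v_\alpha\int e^{\sqrt2w^r(\alpha)\sigma-r(1)\sigma^2}\,\d\mu(\sigma).
\end{equation*}
Let $f$ be the Lipschitz viscosity solution, in the sense of \cite[Definition~4.1]{CM}, of
\begin{equation}\label{e.hj}
\partial_tf-\la\partial_{q_1}f,\partial_{q_2}f\ra=0,\qquad f(0,q)=\phi_{\mu_1}(q_1)+\phi_{\mu_2}(q_2).
\end{equation}
The conjecture of \cite[Section~2]{M} is that $\bar F_N^{\rm bip}$ converges to $f$. By \cite[Theorem~1.4]{CM}, it holds whenever one of the two measures is $\mu_\I$.

\begin{theorem}[Failure of the Hamilton--Jacobi conjecture]\label{t.counter}
There exist $t>0$ and symmetric probability measures $\mu_1,\mu_2$ on $[-1,1]$, each with four atoms, such that
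\begin{equation*}
\lim_{N\to\infty}\bar F_N^{\rm bip}(t,0)>f(t,0).
\end{equation*}
\end{theorem}

The Ising assumption in \cite[Theorem~1.4]{CM} therefore cannot be removed, nor weakened to symmetry, even at $q=0$.

\subsection{Outline of the proof and organization of the paper}

Section~\ref{s.prelim} gathers standard tools. As in \cite{BM,CHI}, we sort the configurations by their empirical measure. Permutations of the sites act transitively on each of the resulting slices. In Section~\ref{s.convex}, we show that transitivity alone makes the cascade transform convex. The proof uses the $L^2$ method of H\"ormander and Demailly \cite{Dem,Hor} for two-forms.

Section~\ref{s.bounds} contains two bounds on the free energy. The lower bound adapts the analysis at a contact point from \cite{M}, with the number of patterns playing the role of time. The upper bound is a cavity computation in the manner of \cite{ASS}, in which a block of spins is treated as a single spin, as in \cite{Csph,CM}. The idea of closing the gap between two such bounds by convexity comes from \cite{CIM}. Theorem~\ref{t.main} is deduced in Section~\ref{s.proof}.

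Section~\ref{s.counter} proves Theorem~\ref{t.counter} and is independent of Sections~\ref{s.convex} to~\ref{s.proof}. We construct a first-order transition between two phases with the same mean overlap, one of which breaks replica symmetry. At this transition, the subsolution inequality fails.

\section{Cascades and overlaps}\label{s.prelim}

We call $U$ \emph{regular} if $U$ and its derivatives in $s$ up to order three are bounded by a deterministic constant, and $U$ is equicontinuous in $\nu$, uniformly in $s$. Until Section~\ref{s.proof}, the function $U$ is regular and does not depend on $\nu$. Bounded subsets of $\cQ$ are precompact in $L^2$, and limits of paths are taken in this sense.

\subsection{Cascades}

Attach independent marks to the vertices of the tree, with a law that depends only on the depth. Let $X_\alpha$ be a fixed function $X_k$ of the marks on the path to $\alpha$, with finite exponential moments. Set $X_{l-1}:=\zeta_l^{-1}\log\E_le^{\zeta_lX_l}$, where $\E_l$ integrates the mark of depth $l$. We use the following two facts \cite{BS}, \cite[Chapters~2 and~4]{Pbook}.

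\begin{itemize}
\item[(C1)] We have $\log\sum_\alpha v_\alpha e^{X_\alpha}=X_0+\log(W'/W)$. Given the mark of the root, each of $W$ and $W'$ has the law of the total mass of the unnormalized cascade, which has finite moments of small positive and negative orders. In particular, $\E\log\sum v_\alpha e^{X_\alpha}=\E X_0$.
\item[(C2)] Sample replicas $(\alpha^\ell)$ with weights proportional to $v_\alpha e^{X_\alpha}$. The averaged law of the array $(\alpha^\ell\wedge\alpha^{\ell'})$ does not depend on $X$, and $\alpha^1\wedge\alpha^2=\zeta_l$ with probability $\zeta_{l+1}-\zeta_l$. Given this array, the marks on the subtree spanned by the replicas form a tree-indexed Markov chain, with transition densities $e^{\zeta_l(X_l-X_{l-1})}$.
\end{itemize}
If $X$ is a sum of terms with independent marks, then $X_0$ is additive and the Markov chain is a product.

\subsection{Systems with fixed self-overlap}

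A \emph{system} of size $N$ is a finite weighted family $\Sigma$ of $D$-by-$N$ matrices $\sigma$ with uniformly bounded columns, such that $\sigma\sigma^\intercal/N$ equals a fixed matrix $Q$. The overlap of two replicas is $R_{12}:=\sigma^1(\sigma^2)^\intercal/N$. We write $\bar F_{\Sigma,M}(q)$ for the quantity \eqref{e.F} with $M$ patterns, where the $x_i$ are the columns of $\sigma$ and the integral is the weighted sum over $\Sigma$. We set $\psi_\Sigma(q_1):=\bar F_{\Sigma,0}(q)$, and we write $\cA_Q$ for \eqref{e.A} with $Q$ in place of $Q_\nu$. Gibbs averages are denoted by $\la\cdot\ra$.

By Gaussian integration by parts, the derivatives of $\psi_\Sigma$ and $\cA_Q$ at a step path are the step paths whose values on $[\zeta_l,\zeta_{l+1})$ are
\begin{equation}\label{e.der}
\E\la R_{12}\mid\alpha^1\wedge\alpha^2=\zeta_l\ra
\quad\text{and}\quad
\tfrac12\E\la\nabla U(S^1)\nabla U(S^2)^\intercal\mid\alpha^1\wedge\alpha^2=\zeta_l\ra.
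\end{equation}
Here $S$ is the argument of $U$ in \eqref{e.A}, and $z$ is part of the configuration. By (C2), each expression has the form $\E[m_lm_l^\intercal]$ for a martingale $(m_l)$. Hence $\nabla\psi_\Sigma$ belongs to $\cQ$ and is at most $Q$, while $\lambda\nabla\cA_Q$ belongs to the compact convex set
\begin{equation*}
\cK:=\{r\in\cQ:\ r\le\tfrac\lambda2\|\nabla U\|_\infty^2\,\Id\}.
\end{equation*}
Integrating along a segment and passing to the limit, we find that for all $p,p'\le Q$,
\begin{equation}\label{e.incr}
\lambda\cA_Q(p')-\lambda\cA_Q(p)=\la p'-p,\bar r\ra\qquad\text{for some }\bar r\in\cK.
\end{equation}
Gaussian interpolation also gives $|\cA_Q(p)-\cA_{Q'}(p)|\le C|Q-Q'|$.

Let $\cC(Q)$ be the set of functions $\psi:\cQ\to\R$ that have, at every point, a subgradient $p\in\cQ$ with $p\le Q$. Such functions are convex and uniformly Lipschitz. By compactness, a pointwise limit of functions in $\cC(Q_n)$ belongs to $\cC(\lim Q_n)$. We set
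\begin{equation*}
\cP(\psi,Q):=\sup_{p\in\cQ,\ p\le Q}\big\{\la p,q_1\ra+\lambda\cA_Q(p)-\psi^*(p)\big\}.
\end{equation*}

\begin{lemma}[Stability of the formula]\label{l.stab}
Let $\psi\in\cC(Q)$ and $\psi'\in\cC(Q')$. If $|Q-Q'|\le\eta$ and $\psi\le\psi'+\eta$ on $q_1+\cK$, then $\cP(\psi,Q)\le\cP(\psi',Q')+C\eta$.
\end{lemma}

\begin{proof}
Let $\hat Q:=Q+\eta\,\Id$, which dominates $Q$ and $Q'$. It suffices to show that
\begin{equation*}
\sup_{p\le\hat Q}\min_{r\in\cK}\big\{\lambda\cA_{\hat Q}(p)+\psi(q_1+r)-\la p,r\ra\big\}=\sup_{p'\le Q}\big\{\la p',q_1\ra+\lambda\cA_{\hat Q}(p')-\psi^*(p')\big\},
\end{equation*}
since the same identity then holds for $(\psi',Q')$. The inequality $\ge$ follows from the definition of $\psi^*$. Conversely, write $\psi(q_1+r)=\max_{p'\le Q}\{\la p',q_1+r\ra-\psi^*(p')\}$, and exchange $\min_r$ and $\max_{p'}$ by the minimax theorem. Then choose $r$ to be the path $\bar r$ given by \eqref{e.incr} for the pair $(p,p')$.
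\end{proof}

\subsection{Perturbation and synchronization}\label{s.pert}

Let $\bR_{12}:=\diag(R_{12},\alpha^1\wedge\alpha^2)$, a matrix of size $D+1$. Let $(C_\kappa)_{\kappa\ge1}$ enumerate the functions $\bR\mapsto\prod_{i\le m}a_i\cdot\bR^{\circ d}a_i$, where $m,d\ge1$, the $a_i$ are rational vectors, and $\circ$ denotes entrywise powers. We rescale each $C_\kappa$ so that it is bounded by $1$ and $1$-Lipschitz on the relevant range. Let $h_\kappa(\sigma,\alpha)$ be independent centered Gaussian processes with covariances $C_\kappa(\bR_{12})$. They can be realized as sums of marks along the tree.

With $s_N:=N^{1/3}$ and $\beta\in[1,2]^\N$, we add $s_N\sum_\kappa2^{-\kappa}\beta_\kappa h_\kappa$ to the Hamiltonian. This changes the expected logarithm of the partition function $Z$ by $O(s_N^2)=o(N)$. We also set
\begin{equation*}
\pen_N(\beta):=16s_N^2\sum_\kappa4^{-\kappa}(\beta_\kappa-\tfrac32)^2.
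\end{equation*}
Below, $M=O(N)$, the paths remain bounded, and the partition is fixed.

With or without the perturbation, there is $\eta_0>0$ such that
\begin{equation}\label{e.conc}
\log\E\exp\big(\eta(\log Z-\E\log Z)\big)\le C+C\eta^2N\qquad\text{for }|\eta|\le\eta_0.
\end{equation}
This follows from (C1) and H\"older's inequality. Indeed, $X_0$ changes by at most $2\|U\|_\infty$ when one pattern is resampled, and it is $O(\sqrt N)$-Lipschitz in the remaining Gaussian variables of the root.

We say that a sequence of perturbed Gibbs measures is \emph{stable} if, for every $\kappa$, there are constants $c_N$ such that $h_\kappa/s_N-c_N\to0$ in probability under $\E\la\cdot\ra$. A sequence of random functions $Y$ is \emph{moderate} if $\E\la e^{c|Y|}\ra$ remains bounded for every $c$.

\begin{lemma}[Stability of the Gibbs measure]\label{l.GG}
If $\beta$ maximizes $\E\log Z-\pen_N$, then the Gibbs measures are stable. If $Y$ is moderate and the measures $\la\cdot\ra$ tilted by $e^Y$ are stable, then so are the measures $\la\cdot\ra$.
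\end{lemma}

\begin{proof}
Let $a(\beta):=\E\log Z$. Integration by parts gives $|\partial_\kappa a|\le4s_N^24^{-\kappa}$, so the maximizer satisfies $|\beta_\kappa-\frac32|\le\frac18$. By convexity and maximality, for $|y|\le\frac14$,
\begin{equation*}
0\le a(\beta+ye_\kappa)-a(\beta)-y\,\partial_\kappa a(\beta)\le16s_N^24^{-\kappa}y^2.
\end{equation*}
Letting $y\to0$ gives $\E\la(h_\kappa-\la h_\kappa\ra)^2\ra\le32$. Since $\log Z$ is convex in $\beta_\kappa$, its derivative lies between its difference quotients. Together with \eqref{e.conc}, this yields
\begin{equation*}
s_N^{-1}\,\E\big|\la h_\kappa\ra-\E\la h_\kappa\ra\big|\le C(\kappa)\big(y+N^{-1/6}y^{-1}\big),\qquad 0<y\le\tfrac14.
\end{equation*}
The first claim follows. For the second one, denote the tilted measure by $\la\cdot\ra_Y$. For every event $E$, the Cauchy--Schwarz inequality gives $\la\mathbf 1_E\ra^2\le\la\mathbf 1_E\ra_Y\la e^Y\ra\la e^{-Y}\ra$.
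\end{proof}

Integration by parts shows that $\E\la h_\kappa^2\ra=O(s_N^2)$. For stable measures, $h_\kappa/s_N-c_N$ thus tends to zero in $L^1$. One more integration by parts shows that every subsequential limit of the array $(\bR_{\ell\ell'})$ satisfies the Ghirlanda--Guerra identities for all the kernels $C_\kappa$.

We then use Panchenko's synchronization theorem \cite{Ppotts,Pvec}. For such an array, there is an increasing Lipschitz function $\Phi$ with values in $S^{D+1}_+$ such that $\bR_{\ell\ell'}=\Phi(\tr\bR_{\ell\ell'})$ for $\ell\ne\ell'$, and the array of traces satisfies the Ghirlanda--Guerra identities. By ultrametricity \cite{Pultra} and \cite[Chapter~2]{Pbook}, this gives the following statement.

\begin{itemize}
\item[(S)] There is an increasing path $\bp=\diag(p,\bar p)$, with $p\le Q$, such that for any step paths $\bp^J\to\bp$, the off-diagonal part of the limit array is the limit in law of the cascade arrays $(\bp^J(\alpha^\ell\wedge\alpha^{\ell'}))$.
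\end{itemize}
By (C2), we have $\bar p=\zeta_l$ on $[\zeta_l,\zeta_{l+1})$. We call $p$ the \emph{overlap path}. The next lemma transfers computations from cascades to the limit.

\begin{lemma}[Continuity]\label{l.cont}
Consider a sequence of random probability measures, moderate functions $Y$, and uniformly bounded functions $T$ of two replicas. Suppose that the array $(Y_\ell,T_{\ell\ell'})$ converges in law under $\E\la\cdot\ra$. Then $\E\log\la e^Y\ra$ converges, and so does the law of $(T_{\ell\ell'})$ under the measure tilted by $e^Y$. The limits depend only on the limit law of the array.
\end{lemma}

\begin{proof}
Replace $\la e^Y\ra$ by the average of $e^Y$ over $K$ further replicas. The error is $O(K^{-1/2})$ in $L^2$, uniformly along the sequence. By Jensen's inequality, both quantities have bounded negative moments. After this replacement, we are computing expectations of uniformly integrable continuous functions of finitely many entries of the array.
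\end{proof}

Suppose that one pattern is added to a stable sequence with overlap path $p$. Given the replicas, the new variables $(S^\ell)$ are Gaussian with covariance $R_{\ell\ell'}+q_2(\alpha^\ell\wedge\alpha^{\ell'})$. By (S), Lemma~\ref{l.cont} and (C2), the limit array is unchanged, and
\begin{equation}\label{e.add}
\E\log\la e^{U(S)}\ra\longrightarrow-\cA_Q(p).
\end{equation}
By Lemma~\ref{l.GG}, removing finitely many patterns preserves stability, and hence also preserves the overlap path.

\section{Convexity of the cascade transform}\label{s.convex}

\begin{theorem}[Concavity in the covariance]\label{t.concave}
Let $\xi$ be a random vector in $\R^d$ with a log-concave density. Let $\mathfrak G$ be a transitive group of permutations of the coordinates that preserves the law of $\xi$. Let $Z_K$ be an independent centered Gaussian vector with covariance $K$. Then $K\mapsto\E\max_i(\xi+Z_K)_i$ is concave on the set of $\mathfrak G$-invariant positive semidefinite matrices.
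\end{theorem}

Let $\rho=e^{-V}$ be a smooth probability density on $\R^d$ with $0\le\nabla^2V\le C\,\Id$. For a vector field $w$, we write $\delta w:=\nabla V\cdot w-\operatorname{div}w$, so that $\delta$ is the adjoint of $\nabla$ in $L^2(\rho)$. We fix a symmetric matrix $\Delta$ and set $F:=\rho^{-1}\Delta\cdot\nabla^2\rho=\delta(\Delta\nabla V)$.

\begin{lemma}[An $L^2$ estimate]\label{l.L2}
Let $\varphi$ be smooth and convex, with bounded derivatives of orders two and three, and let $A:=\nabla^2\varphi$. For every $w\in L^2(\rho)$ with $\delta w=F$, we have
\begin{equation*}
\int(\Delta\cdot A)F\,\rho\le\int(w\cdot Aw)\,\rho.
\end{equation*}
\end{lemma}

\begin{proof}
Since $\int F\rho=0$, we may add $\eps\,\Id$ to $A$ and assume that $A$ is uniformly elliptic. Subscripts on $\varphi$ and $V$ denote derivatives, and repeated indices are summed. Set $w_0:=\Delta\nabla V$ and $T:=\int\tr(A\Delta\nabla^2V\Delta)\rho$. Two integrations by parts give
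\begin{equation}\label{e.J}
\int(\Delta\cdot A)F\rho=\int\Delta_{jk}\varphi_{ijk}(w_0)_i\,\rho=\int(w_0\cdot Aw_0)\rho-T.
\end{equation}

\step{Step 1: A Bochner inequality.}
We view $A$ as a Riemannian metric, and consider differential forms that are square-integrable for this metric and the measure $\rho\,\d x$. We write two-forms as $\omega=ABA$, with $B$ antisymmetric. The adjoint of the exterior derivative is then $\d^*\omega=A\,\delta B$, where $(\delta B)_j:=V_iB_{ij}-\partial_iB_{ij}$.

Let $B$ be smooth and compactly supported. We integrate by parts twice. The terms with third derivatives of $\varphi$ vanish by antisymmetry, and we get
\begin{align*}
\|\d^*\omega\|^2&=\int B_{ij}\varphi_{jl}\,\partial_i(V_kB_{kl}-\partial_kB_{kl})\,\rho\\
&=\int\tr(\nabla^2V\,BAB^\intercal)\rho+\int\varphi_{jl}\,\partial_kB_{ij}\,\partial_iB_{kl}\,\rho.
\end{align*}
At a given point, choose linear coordinates in which $A=\Id$, and set $b_{kij}:=\partial_kB_{ij}$. The third derivatives of $\varphi$ cancel in $\d\omega$, so $(\d\omega)_{kij}=b_{kij}+b_{ijk}+b_{jki}$. Hence $\sum(\d\omega)_{kij}^2=3\sum b_{kij}^2-6\,b_{kij}b_{ikj}$. The last integrand in the display is $b_{kij}b_{ikj}$, and therefore
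\begin{equation}\label{e.bochner}
\int\tr(\nabla^2V\,BAB^\intercal)\rho\le\|\d^*\omega\|^2+C\|\d\omega\|^2.
\end{equation}
Since $A$ and $A^{-1}$ are bounded, a cutoff and Friedrichs' lemma extend \eqref{e.bochner} to every $\omega$ in the domains of both $\d$ and $\d^*$.

\step{Step 2: Duality.}
Consider the one-form $\gamma:=Aw_0$. By the antisymmetry of $B$ and the Cauchy--Schwarz inequality,
\begin{equation*}
|(\d\gamma,\omega)|=\Big|\int\tr(BA\Delta\nabla^2V)\rho\Big|\le T^{1/2}\Big(\int\tr(\nabla^2V\,BAB^\intercal)\rho\Big)^{1/2}.
\end{equation*}
Let $\omega$ be in the domain of $\d^*$. Replacing $\omega$ by its orthogonal projection on $\ker\d$ changes neither $(\d\gamma,\omega)$ nor $\d^*\omega$. By \eqref{e.bochner}, we obtain $|(\d\gamma,\omega)|\le T^{1/2}\|\d^*\omega\|$. The Riesz theorem then gives a one-form $\gamma'$ with $\d\gamma'=\d\gamma$ and $\int(\gamma'\cdot A^{-1}\gamma')\rho\le T$.

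The difference $\gamma-\gamma'$ is closed, so it is the gradient of a function in $H^1_{\rm loc}$. The field $y:=w-w_0$ satisfies $\delta y=0$. By truncation and cutoff, it is orthogonal to every gradient in $L^2(\rho)$. Thus $\int(y\cdot\gamma)\rho=\int(y\cdot\gamma')\rho$, and
\begin{equation*}
\int(w\cdot Aw)\rho=\int(w_0\cdot Aw_0+2y\cdot\gamma'+y\cdot Ay)\rho\ge\int(w_0\cdot Aw_0)\rho-T.
\end{equation*}
We conclude by \eqref{e.J}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.concave}]
By continuity, it suffices to consider a positive definite $K$ and an invariant direction $\Delta$. Let $\rho_t$ be the density of $\xi+Z_{K+t\Delta}$. The density $\rho:=\rho_0=e^{-V}$ is log-concave, and $\nabla^2V\le K^{-1}$. Since $\partial_t\rho_t=\frac12\Delta\cdot\nabla^2\rho_t$, we must show that
\begin{equation*}
J:=\int(\max_ix_i)\,(\Delta\cdot\nabla^2)^2\rho\le0.
\end{equation*}
Let $\varphi_b(x):=b^{-1}\log\sum_ie^{bx_i}$ and $A_b:=\nabla^2\varphi_b$. Then $J=\lim_{b\to\infty}\int(\Delta\cdot A_b)F\rho$.

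Let $\Omega_i$ be the open cone on which $x_i$ is the unique largest coordinate. By transitivity, $\rho_t(\Omega_i)=1/d$ for all small $t$, and so $\int_{\Omega_i}F\rho=0$. A function that is orthogonal to $\delta w'$ for every $w'\in C_c^\infty(\bigcup_i\Omega_i;\R^d)$ is constant on each $\Omega_i$. Given $\eta>0$, we can thus choose such a field $w'$ with $\|F-\delta w'\|_{L^2(\rho)}\le\eta$.

Log-concave measures satisfy a Poincar\'e inequality \cite{Bob}, so the equation $\delta\nabla u=F-\delta w'$ has a solution. By the Poincar\'e inequality and Bochner's formula, $\nabla u$ and $\nabla^2u$ have norm at most $C\eta$ in $L^2(\rho)$. The identity
\begin{equation*}
\int|\nabla V|^2g^2\rho=\int\big(g^2\tr\nabla^2V+2g\nabla V\cdot\nabla g\big)\rho,
\end{equation*}
applied to the coordinates of $\nabla u$, gives the same bound for $|\nabla V||\nabla u|$. Since $|\nabla\varphi_b|\le1$, we have, uniformly in $b$,
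\begin{equation*}
\int(\nabla u\cdot A_b\nabla u)\rho\le\int|\nabla u|^2(\tr A_b)\rho=-\int\nabla\varphi_b\cdot\nabla(|\nabla u|^2\rho)\le C\eta^2.
\end{equation*}
Moreover, $A_b\to0$ uniformly on the support of $w'$. Lemma~\ref{l.L2} with $w=w'+\nabla u$ yields $J\le C\eta^2$, and $\eta$ is arbitrary.
\end{proof}

We call a system $\Sigma$ \emph{homogeneous} if its weights are equal and some group of permutations of the sites acts transitively on it.

\begin{proposition}[Convexity]\label{p.convex}
If $\Sigma$ is homogeneous, then $\psi_\Sigma\in\cC(Q)$.
\end{proposition}

\begin{proof}
In view of \eqref{e.der}, it suffices to prove convexity among step paths on a fixed partition. Let $X_k(y):=\log\sum_{\sigma\in\Sigma}e^{y\cdot\sigma}$ and $X_{l-1}(y):=\zeta_l^{-1}\log\E e^{\zeta_lX_l(y+Z_l)}$. Here the $Z_l$ are independent Gaussian matrices whose columns are independent with covariance $2q(\zeta_l)-2q(\zeta_{l-1})$, and with covariance $2q(0)$ if $l=0$. By (C1), the quantity $-N\psi_\Sigma(q)$ differs from $\E X_0(Z_0)$ by an affine function of $q$.

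The letter $\Gamma$ denotes independent standard Gumbel variables. For an integer $B$, we set $V_k(y):=\max_\sigma(y\cdot\sigma+\Gamma_\sigma)$ and
\begin{equation*}
V_{l-1}(y):=\max_{i\le B}\Big\{V_l^{(i)}(y+Z_l^{(i)})+\frac{\Gamma_i-\log B}{\zeta_l}\Big\},
\end{equation*}
where the superscripts denote independent copies. Up to a constant, $V_0(Z_0)$ is a maximum of the form in Theorem~\ref{t.concave}, indexed by $\{1,\dots,B\}^k\times\Sigma$. Indeed, the non-Gaussian part is a surjective linear image of independent Gumbel variables, and so it has a log-concave density. The Gaussian part has covariance $2Nq(\alpha^1\wedge\alpha^2)\cdot R_{12}$, which is linear in $q$. The automorphisms of the tree and the symmetries of $\Sigma$ generate a transitive group that preserves both parts. Hence $\E V_0(Z_0)$ is concave in $q$.

By the max-stability of the Gumbel law, $V_k(y)$ has the law of $X_k(y)+\Gamma$, and $V_{l-1}(y)$ has the law of
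\begin{equation*}
\frac1{\zeta_l}\log\bigg(\frac1B\sum_{i\le B}e^{\zeta_lV_l^{(i)}(y+Z_l^{(i)})}\bigg)+\frac\Gamma{\zeta_l}.
\end{equation*}
We argue by downward induction on $l$. Jensen's inequality gives $\sup_B\E e^{\zeta V_l(y)}\le Ce^{C|y|}$ for every real $\zeta<\zeta_{l+1}$. The summands above are therefore uniformly integrable. By the weak law of large numbers, $V_l(y)$ converges in law to $X_l(y)+c_l+\Gamma/\zeta_{l+1}$ as $B\to\infty$, where $c_l$ does not depend on $q$ or $y$. It follows that $\E V_0(Z_0)$ converges to $\E X_0(Z_0)$ plus a constant.
\end{proof}

\section{Bounds at fixed self-overlap}\label{s.bounds}

\begin{proposition}[Lower bound]\label{p.lower}
Let $\Sigma_N$ be systems of size $N$ whose self-overlaps converge to $Q$, and suppose that $\psi_{\Sigma_N}$ converges pointwise to $\psi$. Then
\begin{equation*}
\liminf_{N\to\infty}\bar F_{\Sigma_N,M_N}(q)\ge\cP(\psi,Q).
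\end{equation*}
\end{proposition}

\begin{proof}
We fix $p\le Q$ with $\psi^*(p)<\infty$. Approximating $p$ from below does not increase $\psi^*(p)$, so we may assume that $p$, $q_1$ and $q_2$ are step paths on one partition. Let $a(M,r,\beta)$ be the expected logarithm of the perturbed partition function with $M$ patterns and with $q_1+r$ in place of $q_1$. For $\eps,\delta\in(0,1)$, we maximize
\begin{equation*}
\Xi:=a(M,r,\beta)-\pen_N(\beta)+N\la p,r\ra-N\delta\la r,r\ra+M\big(\cA_Q(p)-\eps\big)
\end{equation*}
over $0\le M\le M_N$, $\beta\in[1,2]^\N$, and step paths $r\in\cQ$ on the partition.

Since $\psi_{\Sigma_N}(q_1+r)\ge\psi_{\Sigma_N}(q_1)$ and $U$ is bounded, a maximizer exists and satisfies $|r|_{L^2}\le C/\delta$. On this compact set, $\psi_{\Sigma_N}$ converges uniformly. At the maximizer, we therefore have
\begin{equation}\label{e.Xi}
\Xi/N\le\psi^*(p)-\la p,q_1\ra-\delta\la r,r\ra+CM/N+o(1).
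\end{equation}
Comparing with the value at $M=0$ and $r=0$, we see that $\delta\la r,r\ra\le C$ for large $N$, with $C$ independent of $\delta$.

Suppose that the maximizer has $M\ge1$ along a subsequence. By Lemma~\ref{l.GG}, the Gibbs measures at the maximizer are stable. Along a further subsequence, they have an overlap path $\tilde p$, and $r$ converges. Optimality in $M$ and \eqref{e.add} give
\begin{equation}\label{e.optM}
\cA_Q(\tilde p)\le\cA_Q(p)-\eps.
\end{equation}
For a step path $\rho\in\cQ$ on the partition, the derivative of $a$ in the direction $\rho$ is $-N\E\la\rho(\alpha^1\wedge\alpha^2)\cdot R_{12}\ra$. Optimality in $r$ and (S) give
\begin{equation*}
\la\tilde p-p,\rho\ra\ge-C\sqrt\delta\,|\rho|_{L^2}.
\end{equation*}
Let $\bar r$ be given by \eqref{e.incr} for the pair $(p,\tilde p)$, and let $\rho$ be obtained by averaging $\bar r$ over each cell of the partition. We have $\la p,\bar r\ra=\la p,\rho\ra$. We also have $\la\tilde p,\bar r\ra\ge\la\tilde p,\rho\ra$, because $(\tilde p(u)-\tilde p(u'))\cdot(\bar r(u)-\bar r(u'))\ge0$ for all $u,u'$. Hence $\cA_Q(\tilde p)\ge\cA_Q(p)-C\sqrt\delta$. This contradicts \eqref{e.optM} if $\delta$ is small enough in terms of $\eps$.

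For such $\delta$ and large $N$, the maximizer thus has $M=0$. Comparing \eqref{e.Xi} with the value of $\Xi$ at $M=M_N$ and $r=0$ yields
\begin{equation*}
-\bar F_{\Sigma_N,M_N}(q)+\lambda(\cA_Q(p)-\eps)\le\psi^*(p)-\la p,q_1\ra+o(1).
\end{equation*}
We let $\eps\to0$ and optimize over $p$.
\end{proof}

\begin{proposition}[Upper bound for products of blocks]\label{p.upper}
Let $\Sigma$ be a homogeneous system of size $n$ with self-overlap $Q$, and suppose that $\lambda=m/n$ for an integer $m$. Then
\begin{equation*}
\limsup_{L\to\infty}\bar F_{\Sigma^L,mL}(q)\le\cP(\psi_\Sigma,Q).
\end{equation*}
\end{proposition}

\begin{proof}
We may assume that the weights of $\Sigma$ sum to one. We write $N:=nL$ and $\psi:=\psi_\Sigma$.

\step{Step 1: The reference system.}
Let $a_L(\beta)$ be the expected logarithm of the perturbed partition function with $L$ blocks and $mL$ patterns. Let $\beta^L$ maximize $a_L-\pen_N$, and let $A_L$ be the maximum. Then $A_L/N+\bar F_{\Sigma^L,mL}(q)\to0$. Since $s_{N+n}^2-s_N^2\to0$, we also have $A_{L+1}-A_L\ge a_{L+1}(\beta^L)-a_L(\beta^L)-o(1)$. Therefore
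\begin{equation}\label{e.ASS}
\limsup_{L\to\infty}\bar F_{\Sigma^L,mL}(q)\le\frac1n\limsup_{L\to\infty}\big(a_L(\beta^L)-a_{L+1}(\beta^L)\big).
\end{equation}
We work along a subsequence that attains the right-hand side.

Write a configuration with $L+1$ blocks as $(\sigma,\tau)$, with $\tau\in\Sigma$. We replace its perturbation by the perturbation of $\sigma$ alone. The two covariances differ by $O(N^{-1/3})$. By Gaussian interpolation, this changes $a_{L+1}$, and averages of bounded functions of two replicas, by $o(1)$.

Let $\la\cdot\ra$ be the Gibbs measure with $L$ blocks in which each $S_j$ is replaced by $S_j^0:=(N+n)^{-1/2}\sigma g_j+\tilde w_j^{q_2}(\alpha)$, where $g_j:=(g_{ij})_{i\le N}$. Under $\la\cdot\ra$, we sample $\tau$ independently and uniformly. Let $g_j'\in\R^N$ and $g_j''\in\R^n$ be new standard Gaussian vectors, and set
\begin{align*}
Y&:=\sum_{j\le mL}\Big[U_j\Big(S_j^0+\sqrt{\tfrac n{N(N+n)}}\,\sigma g_j'\Big)-U_j(S_j^0)\Big],\\
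Y'&:=\sum_{j\le mL}\Big[U_j\Big(S_j^0+\tfrac{\tau g_j''}{\sqrt{N+n}}\Big)-U_j(S_j^0)\Big]\\
&\qquad+\sqrt2\sum_{i\le n}w_{N+i}^{q_1}(\alpha)\cdot\tau_i-n\,q_1(1)\cdot Q+\sum_{j=mL+1}^{mL+m}U_j(S_j).
\end{align*}
The last sum contains the $m$ new patterns of the system with $L+1$ blocks. Tilting $\la\cdot\ra$ by $e^Y$ or $e^{Y'}$ gives, in law, the system with $L$ or $L+1$ blocks. Hence
\begin{equation}\label{e.diff}
a_L(\beta^L)-a_{L+1}(\beta^L)=\E\log\la e^Y\ra-\E\log\la e^{Y'}\ra+o(1).
\end{equation}
Given the reference system and the configuration, the terms in square brackets are independent and bounded, with mean and variance $O(1/N)$. So $Y$ and $Y'$ are moderate, and $\la\cdot\ra$ is stable by Lemma~\ref{l.GG}. We extract a subsequence along which (S) holds, with path $\bp=\diag(p,\bar p)$.

We choose the approximations $\bp^J=\diag(p^J,\bar p)$ as follows. The cells are the intersections of the original cells with the level sets of $\lfloor2^J\tr\bp\rfloor$, and on each cell, $\bp^J$ is the value of $\bp$ at the left endpoint. Then
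\begin{equation}\label{e.cells}
\text{every interval on which $\bp$ is constant lies in a single cell.}
\end{equation}

\step{Step 2: The overlaps of the patterns.}
For replicas $\ell$ and $\ell'$, we set
\begin{equation*}
G_{\ell\ell'}:=\frac1{2N}\sum_{j\le mL}\nabla U_j(S_j^{0,\ell})\nabla U_j(S_j^{0,\ell'})^\intercal,\qquad b_\ell:=\frac1{2N}\sum_{j\le mL}\nabla^2U_j(S_j^{0,\ell})\cdot Q.
\end{equation*}
Let $r^J:=\lambda\nabla\cA_Q(p^J)$. With the Gibbs measure that defines $\cA_Q(p^J)$, let
\begin{equation*}
r_*^J:=\tfrac\lambda2\E\la\nabla U(S)\nabla U(S)^\intercal\ra\ge r^J(1),\qquad b^J:=\tfrac\lambda2\E\la\nabla^2U(S)\ra\cdot Q.
\end{equation*}
Along a subsequence in $J$, these converge to some $r$, $r_*$ and $b$. We claim that the array $(\bR,G,b_\ell)$ has the same limit in law as the cascade array in which
\begin{equation}\label{e.array}
\bR_{\ell\ell'}=\bp^J(\alpha^\ell\wedge\alpha^{\ell'}),\quad G_{\ell\ell'}=r^J(\alpha^\ell\wedge\alpha^{\ell'})\quad(\ell\ne\ell'),\qquad G_{\ell\ell}=r_*^J,\quad b_\ell=b^J.
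\end{equation}
All entries are bounded, so it suffices to compare moments. Consider a monomial of degree $d$ in the entries of $G$ and $(b_\ell)$, multiplied by a continuous function of finitely many $\bR_{\ell\ell'}$. The patterns are exchangeable. Up to an error $O(1/N)$, we may thus replace the $d$ factors by the contributions of $d$ distinct patterns, each multiplied by $mL$.

We now view these $d$ patterns as a tilt of the system from which they are removed. That system is stable and has the same overlap path. By Lemma~\ref{l.cont}, the moment has the same limit as the corresponding moment for the cascade with path $\bp^J$, tilted by $d$ patterns. By (C2), these patterns are independent given the array $(\alpha^\ell\wedge\alpha^{\ell'})$. By \eqref{e.der}, their conditional means are the values in \eqref{e.array}. This proves the claim.

\step{Step 3: The cavity increments.}
We expand the terms in square brackets to second order. Given the reference system and the replicas, the third-order terms and the fluctuations of the second-order terms are $O(N^{-1/2})$ in $L^2$. Up to vanishing errors, $(Y_\ell)$ is therefore Gaussian, with mean $nb_\ell$ and covariance $2nG_{\ell\ell'}\cdot R_{\ell\ell'}$. Likewise, the first sum in $(Y'_\ell)$ is Gaussian, with mean $nb_\ell$ and covariance $2G_{\ell\ell'}\cdot\tau^\ell(\tau^{\ell'})^\intercal$.

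By Step~2 and Lemma~\ref{l.cont}, we may compute with the arrays \eqref{e.array} and let $J\to\infty$. For these arrays, the Gaussian fields are cascade fields, plus a noise that is independent between replicas and accounts for $r_*^J-r^J(1)$. Integrating this noise and using (C1), we obtain
\begin{align*}
\E\log\la e^Y\ra&\longrightarrow n(b+Q\cdot r_*)-n\la p,r\ra,\\
\E\log\la e^{Y'}\ra&\longrightarrow n(b+Q\cdot r_*)-n\psi(q_1+r)-m\cA_Q(p).
\end{align*}
With \eqref{e.ASS} and \eqref{e.diff}, this gives
\begin{equation}\label{e.crit}
\limsup_{L\to\infty}\bar F_{\Sigma^L,mL}(q)\le\psi(q_1+r)-\la p,r\ra+\lambda\cA_Q(p).
\end{equation}

\step{Step 4: Identification of $p$.}
Let $\hat p$ be a subsequential limit of $\nabla\psi(q_1+r^J)$. By Proposition~\ref{p.convex}, it is a subgradient of $\psi$ at $q_1+r$.

In the system with $L+1$ blocks and its original perturbation, the blocks are exchangeable. For every continuous function $\chi$, the quantities $n^{-1}\tau^1(\tau^2)^\intercal\chi(\bR_{12})$ and $R_{12}\,\chi(\bR_{12})$ thus have the same average in this system. We pass to the limit using Lemma~\ref{l.cont}, (C2) and \eqref{e.der}, and get
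\begin{equation*}
\int_0^1\hat p\,\chi(\bp)=\int_0^1p\,\chi(\bp).
\end{equation*}
Each path $\nabla\psi(q_1+r^J)$ is constant on the cells of $\bp^J$. By \eqref{e.cells}, the path $\hat p$ is therefore a measurable function of $\bp$, and so $\hat p=p$. It follows that $\psi^*(p)=\la p,q_1+r\ra-\psi(q_1+r)$. The right-hand side of \eqref{e.crit} thus equals $\la p,q_1\ra+\lambda\cA_Q(p)-\psi^*(p)$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

We first assume that $\cX$ and $\Theta$ are finite, and that $\mu$ and $\pi$ have full support. We fix the marks, and assume that their empirical measure converges to $\pi$, as it does almost surely. A \emph{type} is a possible value $\nu_N$ of $L_N$. The \emph{slice} $\Sigma(\nu_N)$ is the set of configurations with $L_N=\nu_N$, weighted by $\mu^{\otimes N}$. It is a homogeneous system, under the permutations that preserve the marks.

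There are polynomially many types. By \eqref{e.conc} with $\eta=N^{-1/2}$, we have, given the marks and for regular $U$,
\begin{equation}\label{e.types}
\bar F_N(q)=\min_{\nu_N}\bar F_{\Sigma(\nu_N),M_N}(q)+o(1),
\end{equation}
where the activation function on $\Sigma(\nu_N)$ is $U(\cdot,\nu_N)$.

We will use the following construction. Let $\nu_N\to\nu$ and $\eps>0$, and let $\nu_n'$ be a fixed type with $(1-\eps)\nu_n'\le\nu_N$ for all large $N$. With $L:=\lfloor(1-\eps)N/n\rfloor$, the measure $N\nu_N-nL\nu_n'$ is nonnegative and integer-valued. After reordering the sites, we thus have
\begin{equation}\label{e.blocks}
\Sigma(\nu_N)\supseteq\Sigma(\nu_n')^L\times\{\text{one configuration of the other }N-nL\text{ sites}\}.
\end{equation}

The next lemma is a variant, with marks, of \cite[Proposition~4.1]{CHI}.

\begin{lemma}[Cascade transform of a slice]\label{l.slice}
If $\nu_N\to\nu$, then $\psi_{\Sigma(\nu_N)}\to\psi_\nu$ pointwise. In particular, $\psi_\nu\in\cC(Q_\nu)$.
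\end{lemma}

\begin{proof}
Fix a step path $r$. On the slice, $\sum_ih(\sigma_i,\theta_i)=N\int h\,\d\nu_N$. Dropping the constraint and using additivity, we get $\liminf\psi_{\Sigma(\nu_N)}(r)\ge\int h\,\d\nu-\Lambda(h,r)$ for every $h$.

For the converse, let $\Lambda_0(h)$ be defined as $\Lambda(h,r)$, but with $(\sigma,\theta)$ restricted to the support of $\nu$. The function $\Lambda_0$ is differentiable, and $\Lambda_0(h)-\int h\,\d\nu$ is coercive modulo functions of $\theta$. It thus has a minimizer $h_*$, at which $\nabla\Lambda_0(h_*)=\nu$. As in \eqref{e.types}, for every $h$,
\begin{equation*}
\Lambda_0(h)=\lim_{n\to\infty}\max_{\nu'}\Big\{\int h\,\d\nu'-\psi_{\Sigma(\nu')}(r)\Big\},
\end{equation*}
where $\nu'$ ranges over the types of size $n$ carried by the support of $\nu$. Let $\nu_n'$ be a maximizer for $h=h_*$. Every limit point of $(\nu_n')$ is a subgradient of $\Lambda_0$ at $h_*$. Hence $\nu_n'\to\nu$, and
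\begin{equation*}
\psi_{\Sigma(\nu_n')}(r)\longrightarrow\int h_*\,\d\nu-\Lambda_0(h_*)\le\psi_\nu(r).
\end{equation*}
The inequality follows by sending $h$ to $-\infty$ outside the support of $\nu$. For $\eps>0$ and $n$ large, \eqref{e.blocks} and additivity give $\limsup_N\psi_{\Sigma(\nu_N)}(r)\le\psi_{\Sigma(\nu_n')}(r)+C\eps$. This proves the convergence at step paths, and it extends to $\cQ$ by the uniform Lipschitz bound. The last claim follows from Proposition~\ref{p.convex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We write $\cP(\nu)$ for the supremum in \eqref{e.main}.

\step{Step 1: Finite spaces and regular $U$.}
By \eqref{e.types} and compactness, it suffices to show that $\bar F_{\Sigma(\nu_N),M_N}(q)\to\cP(\nu)$ whenever $\nu_N\to\nu$, possibly along a subsequence. The average over the marks is then handled by dominated convergence. We may replace $U(\cdot,\nu_N)$ by $U(\cdot,\nu)$. The lower bound follows from Proposition~\ref{p.lower} and Lemma~\ref{l.slice}.

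For the upper bound, let $\nu_n'\to\nu$ be types carried by the support of $\nu$, and restrict the slice as in \eqref{e.blocks}. We then discard the frozen sites and replace $M_N$ by $\lceil\lambda n\rceil L$. The covariances of the $S_j$ change by $O(\eps)$, and the number of patterns changes by $O(\eps+1/n)N$. By Gaussian interpolation and Proposition~\ref{p.upper},
\begin{equation*}
\limsup_{N\to\infty}\bar F_{\Sigma(\nu_N),M_N}(q)\le\cP\big(\psi_{\Sigma(\nu_n')},Q_{\nu_n'}\big)+C(\eps+1/n).
\end{equation*}
We let $n\to\infty$, using Lemmas~\ref{l.stab} and~\ref{l.slice}, and then $\eps\to0$.

\step{Step 2: Compact spaces and regular $U$.}
Take nested finite partitions of $\cX$ and $\Theta$ into cells of diameter at most $\delta$. Let $T_\delta$ send each point of $\cX\times\Theta$ to a representative of its product cell. Replacing $(\sigma_i,\theta_i)$ by $T_\delta(\sigma_i,\theta_i)$ gives a model on finite spaces, whose functionals we denote by $\psi^\delta$ and $\cP^\delta$. By Gaussian interpolation, this changes $\bar F_N(q)$ by $o_\delta(1)$, uniformly in $N$. It also changes $\Lambda(h,r)$ by $o_\delta(1)$, uniformly in $h$ and in bounded $r$.

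Let $\nu\in\cM$, and let $\nu_\delta$ be its image under $T_\delta$. Restricting to functions $h$ that are constant on cells gives $\psi^\delta_{\nu_\delta}\le\psi_\nu+o_\delta(1)$ on bounded sets. Every bounded $h$ is a bounded limit of such functions, almost everywhere for $\nu+\mu\otimes\pi$. Hence $\psi^\delta_{\nu_\delta}\to\psi_\nu$ pointwise, and $\psi_\nu\in\cC(Q_\nu)$. Lemma~\ref{l.stab} now gives $\inf\cP^\delta\le\inf\cP+o_\delta(1)$.

Conversely, let $\nu'$ be admissible for the finite model. Let $\nu\in\cM$ have image $\nu'$ and a density, relative to $\mu\otimes\pi$, that is constant on cells. Averaging $h$ over the cells preserves $\int h\,\d\nu$. By Jensen's inequality, it also decreases $\Lambda(h,r)$ once $x$ is replaced by $x\circ T_\delta$. Therefore $\psi_\nu\le\psi^\delta_{\nu'}+o_\delta(1)$ on bounded sets, and Lemma~\ref{l.stab} gives $\inf\cP\le\inf\cP^\delta+o_\delta(1)$. We conclude by Step~1.

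\step{Step 3: General $U$.}
By \eqref{e.growth} and equicontinuity, a cutoff followed by a mollification gives a regular $U^\eps$ with $|U-U^\eps|\le\eps(1+|s|^2)$. The free energy with activation function $U+\eta(1+|s|^2)$ is concave in $\eta$. Jensen's inequality, applied in both directions, bounds it uniformly in $N$ for $\eta$ in a fixed neighborhood of zero. It is thus uniformly Lipschitz near $\eta=0$. Since the free energy is monotone in the activation function, replacing $U$ by $U^\eps$ changes it by $O(\eps)$. The same argument applies to $\cA_\nu(p)$, uniformly in $\nu$ and $p$.
\end{proof}

\section{Proof of Theorem~\ref{t.counter}}\label{s.counter}

In this section, $D=1$. We allow spin measures of any finite mass, since normalizing them adds the same constant to $\bar F_N^{\rm bip}$ and to $f$. We also allow any bounded support and work at $t=1$; a rescaling of the spins and of $t$ brings the support back to $[-1,1]$, see \cite[Remark~5.3]{CM}. We write $\phi_\I:=\phi_{\mu_\I}$ and $K:=\{r\in\cQ:r\le1\}$. Real numbers are identified with constant paths.

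The equation \eqref{e.hj} is posed on the cone of pairs of increasing square-integrable paths. The viscosity inequalities hold up to the boundary of the cone, for a Lipschitz extension of the nonlinearity that coincides with $\la p_1,p_2\ra$ on a large bounded part of the cone. We use the following results.

\begin{itemize}
\item[(V1)] For an initial condition that is Lipschitz in $L^1$ and increasing for the dual cone, there is a unique Lipschitz viscosity solution. It does not depend on the extension, and it is monotone in the initial condition \cite[Proposition~3.8, Theorem~4.7 and Remark~4.10]{CX}.
\item[(V2)] Consider reference measures, not necessarily product measures, under which both layers have squared norm $O(N)$, and such that the enriched free energy converges at $t=0$. Then the lower limit of the enriched free energy is at least the viscosity solution \cite[Theorem~2.7]{M}; see the proof of \cite[Proposition~5.1]{CM}.
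\item[(V3)] Let $\mu$ be supported in $[-1,1]$. The gradient $\nabla\phi_\mu$ takes values in $K$ and is Lipschitz in $L^1$, and $\phi_\I$ is convex. The enriched free energy of the bipartite model with spin laws $(\mu,\mu_\I)$ converges to
\begin{equation}\label{e.u}
u_\mu(t,q)=\max_{r\in K}\big\{\la r,q_2\ra+\phi_\mu(q_1+tr)-\phi_\I^*(r)\big\}.
\end{equation}
See \cite[Lemma~3.2, Proposition~3.4, and Theorems~1.4 and~4.2]{CM}.
\end{itemize}
By \eqref{e.der}, the gradient of $\phi_\mu$ at a constant path is constant. We set $G_\mu(s):=u_\mu(1,s,0)$ for $s\ge0$.

\subsection{Differentiability at constant paths}

Fix $T>1$, and let $y\le T$ be a path. Let $\zeta$ be the distribution function of $y$, viewed as a random variable on $[0,1)$. The representation of Auffinger and Chen \cite{AC} reads
\begin{equation*}
-\phi_\mu(y)=\sup_m\E\Big[\varphi\Big(2\int_0^T\zeta_sm_s\,\d s+\sqrt2B_T\Big)-\int_0^T\zeta_sm_s^2\,\d s\Big],
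\end{equation*}
where $\varphi(x):=\log\int e^{x\sigma-T\sigma^2}\d\mu(\sigma)$, and $m$ ranges over bounded processes adapted to the Brownian motion $B$. Since $\varphi$ is convex, $\phi_\mu$ is concave in the law of $y$.

For $\mu_\I$, the concavity is strict \cite{AC}. The derivative with respect to the law is a convex $C^1$ function $\chi_y$ on $[0,T]$, with $\chi_y'(0)=0$ and $\chi_y'(y(u))=\nabla\phi_\I(y)(u)$; see \cite{WKC}. Hence, for every path $y'\le T$,
\begin{equation}\label{e.tangent}
\phi_\I(y')\le\phi_\I(y)+\int_0^1\big(\chi_y(y')-\chi_y(y)\big),\qquad\text{with equality only if }y'=y.
\end{equation}

\begin{lemma}[Uniqueness of the maximizer]\label{l.unique}
Let $s\ge0$. At $(t,q)=(1,s,0)$, the maximizer $r$ in \eqref{e.u} is unique. With $p:=\nabla\phi_\mu(s+r)$, we have $r=\nabla\phi_\I(p)$. The function $u_\mu$ is Fr\'echet differentiable at this point, relative to its domain, with derivative $(\la p,r\ra,p,r)$.
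\end{lemma}

\begin{proof}
For $y\in\cQ$ and $T>y(1)\vee1$, let $\chi_y^*(a):=\max_{0\le b\le T}\{ab-\chi_y(b)\}$ and
\begin{equation*}
\ell_y(r):=\int_0^1\big(\chi_y^*(r)+\chi_y(y)\big)-\phi_\I(y).
\end{equation*}
This function is affine in the law of $r$, and $\ell_y(r)\ge\la r,y\ra-\phi_\I(y)$. We apply \eqref{e.tangent} to an increasing path $y'$ that attains $\chi_y^*(r)$ pointwise. This gives $\ell_y(r)\le\phi_\I^*(r)$, and equality forces $y'=y$. Since $y<T$ and $\chi_y'(0)=0\le r$, equality therefore implies that $r=\chi_y'(y)=\nabla\phi_\I(y)$. We also see that $\phi_\I^*=\sup_y\ell_y$ is convex in the law of $r$.

Let $r$ be a maximizer, and let $p:=\nabla\phi_\mu(s+r)$. Varying $r$ along line segments gives $\phi_\I^*(r')\ge\phi_\I^*(r)+\la p,r'-r\ra$ for all $r'\in K$. By convex duality, $\phi_\I^*(r)=\la r,p\ra-\phi_\I(p)$. Hence $\ell_p(r)=\phi_\I^*(r)$, and $r=\nabla\phi_\I(p)$.

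Let $r^0$ and $r^1$ be maximizers, and let $r$ be the path whose law is the average of their laws. By concavity, $r$ is a maximizer, and $2\phi_\I^*(r)=\phi_\I^*(r^0)+\phi_\I^*(r^1)$. With $p$ associated with $r$ as above, we must have $\ell_p(r^i)=\phi_\I^*(r^i)$ for both $i$. Thus $r^0=r^1=\nabla\phi_\I(p)$.

By the compactness of $K$, the maximizers at nearby points converge to $r$. The derivative in $(t,q)$ of the expression in \eqref{e.u} is jointly continuous in $(r,t,q)$, and differentiability follows.
\end{proof}

We call $(p,r)$ the \emph{critical pair} at $s$. It is continuous in $s$, and $G_\mu'(s)=\int p$. The path $p$ is constant if and only if $r$ is constant.

\subsection{Two coexisting phases}

\begin{lemma}[Coexistence]\label{l.coex}
There exist a symmetric measure $\mu_1$ on $[-1,1]$ with four atoms, and $c>0$, such that $G_{\mu_1}(s)-cs$ grows linearly at infinity and attains its minimum at two points $0<\tau<\tau'$. The critical pairs $(p,r)$ and $(p',r')$ at these points satisfy
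\begin{equation*}
\int p=\int p'=c\qquad\text{and}\qquad\la p-p',r-r'\ra>0.
\end{equation*}
\end{lemma}

\begin{proof}
\emph{Step 1: Ising spins.}
We first show that the critical pair for $\mu=\mu_\I$ at $s=0$ is not constant. For $y\in K$, we test \eqref{e.u} with $r=\nabla\phi_\I(y)$. By convexity,
\begin{equation*}
G_{\mu_\I}(0)\ge\phi_\I(r)+\phi_\I(y)-\la r,y\ra\ge2\phi_\I(y)+\la r,r-2y\ra\ge2\phi_\I(y)-\la y,y\ra.
\end{equation*}
Suppose that the critical pair $(p,r)$ is constant. Then $p=\nabla\phi_\I(r)$ and $r=\nabla\phi_\I(p)$, so $p=r$ by monotonicity, and $G_{\mu_\I}(0)=2\phi_\I(r)-r^2$. The functional $2\phi_\I(y)-\la y,y\ra$ would thus be maximized by a constant path. Up to an affine transformation, this is the Parisi functional of the Sherrington--Kirkpatrick model at inverse temperature $\sqrt2$ and zero field. This model is beyond the de~Almeida--Thouless line, so the optimizer is not constant \cite{Ton}.

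By continuity, we can fix $\tau_0>0$ at which the critical pair $(p_0,r_0)$ is not constant. We define $\eps\in(0,1)$ by $\eps^2:=\int p_0$.

The function $G_{\mu_\I}$ is convex, as a supremum of convex functions. Suppose that it is affine on an interval, and let $r$ be the maximizer at the midpoint. The convex function $s\mapsto\phi_\I(s+r)-\phi_\I^*(r)$ touches $G_{\mu_\I}$ from below at this point, so it is affine on the interval. It is analytic for $s>0$, and hence affine on $(0,\infty)$. This is impossible, since its slope is less than $1$ while $\phi_\I(s+r)/s\to1$. Therefore $\tau_0$ is the unique minimizer of $G_{\mu_\I}(s)-\eps^2s$.

\step{Step 2: A second minimizer.}
For $W>0$, we set
\begin{equation*}
\mu_1:=\mu_\I+\tfrac12e^{-W}(\delta_{-\eps}+\delta_\eps)\qquad\text{and}\qquad G:=G_{\mu_1}.
\end{equation*}
As $W\to\infty$, the function $\phi_{\mu_1}$ and its gradient converge to those of $\phi_\I$, uniformly over uniformly bounded paths. In particular, $G\to G_{\mu_\I}$ locally uniformly. We have $0\le G(s)-\phi_{\mu_1}(s)\le1$, and $\phi_{\mu_1}(s)$ is a one-dimensional Gaussian integral. Using $\frac12e^{|x|}\le\cosh x\le e^{|x|}$, we obtain
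\begin{equation}\label{e.Gbounds}
\min(s,W+\eps^2s)-2\sqrt s-1\le G(s)\le W+\eps^2s-\eps\sqrt s+2.
\end{equation}
Fix $s_0>\tau_0$ such that $(1-\eps^2)s-2\sqrt s\ge3$ for $s\ge s_0$. For $0<c<\eps^2$, let $m(c)$ and $m'(c)$ be the minima of $G(s)-cs$ over $[0,s_0]$ and over $[s_0,\infty)$. They are continuous in $c$, and $m(c)\le G(0)\le1$.

By \eqref{e.Gbounds}, for fixed $c$, we have $m'(c)\ge2$ when $W$ is large. For fixed $W$, we have $m'(c)\to-\infty$ as $c\uparrow\eps^2$, while $m(c)$ remains bounded. For large $W$, we can thus choose $c=c_W<\eps^2$ with $m(c)=m'(c)$, and such that $c_W\to\eps^2$. The linear growth of $G(s)-cs$ follows from \eqref{e.Gbounds}.

Let $\tau\le s_0\le\tau'$ be the corresponding minimizers. By Step~1, $\tau\to\tau_0$ as $W\to\infty$, and by uniqueness, $(p,r)\to(p_0,r_0)$. The lower bound in \eqref{e.Gbounds} and the choice of $s_0$ give $W\le2\sqrt{\tau'}+2$. Both minimizers are positive for large $W$, so $\int p=\int p'=c$.

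\step{Step 3: The sign of the scalar product.}
Let $z$ be a standard Gaussian variable, and let $\mu^z$ be the probability measure proportional to $e^{\sqrt{2\tau'}z\sigma-\tau'\sigma^2}\d\mu_1(\sigma)$. Then $p'=\E\,\nabla\phi_{\mu^z}(r')$. Since $\tau'\ge(W/2-1)^2$, the measure $\mu^z$ converges to the Dirac mass at $\eps\operatorname{sign}(z)$ as $W\to\infty$. The cascade transform of this Dirac mass has constant gradient $\eps^2$. Hence $p'\to\eps^2$, and $r'=\nabla\phi_\I(p')$ converges to a constant. It follows that
\begin{equation*}
\la p-p',r-r'\ra\longrightarrow\int p_0r_0-\int p_0\int r_0.
\end{equation*}
The limit is positive, because $p_0$ and $r_0$ are increasing and not constant. We fix $W$ large enough.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t.counter}]
We keep the objects of Lemma~\ref{l.coex}, and set $G:=G_{\mu_1}$ and $m:=\min_s\{G(s)-cs\}$. For $a>1$ with $a^2\ge\tau'$, we define
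\begin{equation*}
\mu_2:=\mu_\I+e^{ca^2}(\delta_{-a}+\delta_a).
\end{equation*}
The role of the large atoms is to create a random field on the first layer, whose variance the system is free to optimize.

\step{Step 1: The free energy is at least $m-o_a(1)$.}
We decompose the partition function according to the set $I$ of indices $j$ with $|v_j|=a$, and to the signs of these spins. Let $|I|=k$ and $s:=ka^2/N$. These spins act on the first layer as the constant path $q_1=s$, and they carry the weight $e^{Ncs}$. By Gaussian interpolation, restoring the $k$ missing Ising spins changes the free energy by at most $k/N$. By (V3), the free energy of the corresponding term is thus at least $G(s)-cs-s/a^2-o_N(1)$, uniformly in $k$.

The number of terms with $|I|=k$ is at most $e^{NH(k/N)}$, where $H(x):=-x\log x-(1-x)\log(1-x)+x\log2$. The logarithm of each term is a Lipschitz function of $(g_{ij})$, with squared Lipschitz constant at most $2N(1+s)$. By Gaussian concentration and a union bound,
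\begin{equation*}
\lim_{N\to\infty}\bar F_N^{\rm bip}(1,0)\ge\inf_{0\le s\le a^2}\Big\{G(s)-cs-\frac s{a^2}-H\Big(\frac s{a^2}\Big)-2\sqrt{(1+s)H(s/a^2)}\Big\}.
\end{equation*}
The error terms are $O(\sqrt{1+s})$ uniformly in $a$, and they tend to zero locally uniformly as $a\to\infty$. Since $G(s)-cs$ grows linearly, the right-hand side tends to $m$.

\step{Step 2: An upper bound on $f$ that does not depend on $a$.}
For $s\in\{\tau,\tau'\}$, we set
\begin{equation*}
V_s(t,q):=u_{\mu_1}(t,q_1+ts,q_2)+s\Big(\int q_2-c\Big),
\end{equation*}
so that $V_s(1,0)=m$. Let $f_*$ be the viscosity solution with initial condition $\min(V_\tau,V_{\tau'})(0,\cdot)$. It does not depend on $a$.

Restricting $\mu_2$ to $\{-1,1\}$ or to $\{a\}$ gives $\phi_{\mu_2}(y)\le\phi_\I(y)$ and $\phi_{\mu_2}(y)\le a^2(\int y-c)$. We take a convex combination of these bounds and use that $\phi_\I\ge0$. This yields $\phi_{\mu_2}(y)\le\phi_\I(y)+s(\int y-c)$ for $0\le s\le a^2$. By (V1), we get $f\le f_*$.

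Next, consider the model with spin laws $(\mu_1,\mu_\I)$, and add to its second layer one spin frozen at $\sqrt{sN}$, with weight $e^{Ncs}$. By (V3) and the additivity in (C1), its enriched free energy converges to $V_s$. By (V1) and (V2), we obtain $f_*\le\min(V_\tau,V_{\tau'})$.

\step{Step 3: We have $f_*(1,0)<m$.}
Suppose instead that $f_*(z_0)=m$, where $z_0:=(1,0)$. Then $\frac12(V_\tau+V_{\tau'})$ touches $f_*$ from above at $z_0$. By Lemma~\ref{l.unique}, this function is differentiable at $z_0$, with derivative
\begin{equation*}
P=(P_t,P_1,P_2):=\tfrac12\big(\la p,r+\tau\ra+\la p',r'+\tau'\ra,\ p+p',\ r+r'+\tau+\tau'\big).
\end{equation*}
Given $\eta>0$, choose $\rho\in(0,1)$ such that $f_*(z)\le m+\la P,z-z_0\ra+\frac\eta2|z-z_0|$ for $|z-z_0|\le\rho$. The function
\begin{equation*}
f_*(z)-m-\la P,z-z_0\ra-\eta\sqrt{|z-z_0|^2+\rho^2/64}
\end{equation*}
equals $-\eta\rho/8$ at $z_0$, and it is at most $-\eta\rho/2$ when $|z-z_0|=\rho$.

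Stegall's variational principle \cite{Ste} states that a bounded continuous function on a closed bounded convex subset of a Hilbert space attains its maximum after an arbitrarily small linear perturbation. We apply it with a perturbation of norm at most $\eta/8$. The maximum is then attained in the open ball. The subsolution inequality for $f_*$ therefore holds with a derivative within distance $2\eta$ of $P$. Letting $\eta\to0$ gives $P_t\le\la P_1,P_2\ra$. However, by Lemma~\ref{l.coex},
\begin{equation*}
4\big(P_t-\la P_1,P_2\ra\big)=\la p-p',r-r'\ra+(\tau-\tau')\Big(\int p-\int p'\Big)>0.
\end{equation*}
This is a contradiction.

By Steps~2 and~3, $f(1,0)\le f_*(1,0)<m$, with a gap that does not depend on $a$. By Step~1, we conclude that $\lim_N\bar F_N^{\rm bip}(1,0)>f(1,0)$ when $a$ is large enough.
\end{proof}

\end{document}
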